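\documentclass[a4paper,12pt,leqno]{amsart}

\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{Example}[Proposition]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\wt}{wt}

\newcommand{\Qp}{{\mathbb Q}_p}
\newcommand{\bbV}{{\mathbb V}}
\newcommand{\bB}{{\bf B}}
\newcommand{\bG}{{\bf G}}
\newcommand{\bH}{{\bf H}}
\newcommand{\bT}{{\bf T}}
\newcommand{\fra}{{\mathfrak a}}
\newcommand{\frb}{{\mathfrak b}}
\newcommand{\frg}{{\mathfrak g}}
\newcommand{\frh}{{\mathfrak h}}
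\newcommand{\frm}{{\mathfrak m}}
\newcommand{\frn}{{\mathfrak n}}
\newcommand{\frp}{{\mathfrak p}}
\newcommand{\frq}{{\mathfrak q}}
\newcommand{\frt}{{\mathfrak t}}
\newcommand{\frz}{{\mathfrak z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\ov}{\overline}
\newcommand{\an}{{\rm an}}
\newcommand{\tri}{{\rm tri}}
\newcommand{\pdR}{{\rm pdR}}

\begin{document}

\title[The locally analytic patching functor]{The locally analytic patching functor for $\GL_n$ is Bezrukavnikov's functor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove for all $n$ that the patching functor on the category $\cO$ attached to a definite unitary group in $n$ variables is a direct sum of copies of Bezrukavnikov's functor. This was expected by Hellmann, Hernandez and Schraen, who proved it for $n=3$ at crystalline points. Our proof rests on a rigidity theorem for exact functors and covers semi-stable points as well. It gives a local formula for the spaces of homomorphisms from Orlik-Strauch representations, and from the locally analytic Steinberg representation, to completed cohomology.
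\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine how the locally analytic principal series of $\GL_n$, the locally analytic Steinberg representation and their Jordan-H\"older factors map to spaces of $p$-adic automorphic forms. The factors themselves were found by Orlik and Strauch \cite{OSt} and, for the Steinberg representation, by Orlik and Schraen \cite{OSch}, who had the $p$-adic Langlands correspondence for semi-stable Galois representations in view. Beyond $\GL_2(\Qp)$ the candidates for this correspondence are global objects, and a basic problem is to describe them in local terms. We do so for the part which is seen by the category $\cO$. This proves an expectation of Hellmann, Hernandez and Schraen \cite[remark after Thm.~1.4]{HHS}, which belongs to the categorical local-global compatibility predicted by Emerton, Gee and Hellmann \cite[Expectation 6.2.27]{EGH}.

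Let $\rho$ be the Galois representation of an automorphic form of weight $\lambda$ on a definite unitary group whose component at $p$ is $G=\prod_{v\mid p}\GL_n(F_v)$. Let $\Pi(\rho)$ be the space of locally analytic vectors in the corresponding Hecke eigenspace of completed cohomology. Suppose that $\rho$ is semi-stable above $p$ and choose a refinement, that is, a $(\varphi,N)$-stable complete flag at each $v\mid p$. Its position relative to the Hodge flag is an element $u$ of the Weyl group $W$, and the refinement is called non-critical if $u$ is the longest element $w_0$. The refinement determines two functors on the block of $L(\lambda)$ in the category $\cO$. The first one is a covariant version $\cF$ of the Orlik-Strauch functor. The second one is the patching functor $\cM_\infty$ given by the Taylor-Wiles method. Its values are coherent sheaves on a Galois deformation space, and the fibre of $\cM_\infty(M)$ at $\rho$ is dual to $\Hom_G(\cF(M),\Pi(\rho))$. On the other hand, Bezrukavnikov \cite{Bez} constructed a functor $\cB$ from the same block to coherent sheaves on
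$$X=\widetilde\frg\times_\frg\widetilde\frg,$$
where $\widetilde\frg\to\frg$ is the Grothendieck-Springer resolution.

For crystalline $\rho$, Breuil, Hellmann and Schraen \cite{BHS3} showed that $X$ is a local model for the relevant deformation space. They deduced that the irreducible representations predicted by Breuil's socle conjecture \cite{Br} occur in $\Pi(\rho)$, and Breuil and Ding \cite[App.~A]{BD} bounded their multiplicities from below. The functors $\cM_\infty$ and $\cB$ were compared in \cite{HHS} for $n=3$, by a d\'evissage which uses parabolic Verma modules. He \cite{He} studied the case of maximal monodromy under a hypothesis on the trianguline variety, and Ding \cite{Di} treated maps from the Steinberg representation in the non-critical case.

Our method is a rigidity theorem: every exact functor with the support and depth properties of a patching functor is a multiple of $\cB$. By Soergel's theory such a functor is determined by its value $\cN$ on the antidominant projective, so that, as in \cite{HHS}, the problem is one of freeness. Diamond's argument \cite{Dia} does not apply directly, since $X$ is reducible and its components are singular. We show that the components are regular in codimension two, and we deduce from Soergel's structure theorem at non-integral weights that $\cN$ is free in codimension two. In higher codimension we argue by induction on punctured spectra, in the spirit of Grothendieck's parafactoriality theorem. There the obstruction is a divisor which misses one component of $X$. Because the boundary of a Schubert variety is set-theoretically a hypersurface, it then misses all of them. To reach semi-stable points we prove that $X$ is a local model there, too.

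Our main result is as follows. Let $X_w$, $w\in W$, be the irreducible components of $X$, and let $x_u\in X$ be the point given by $0\in\frg$ and two flags in position $u$. Let $b_u(M)$ be the dimension of the fibre of $\cB(M)$ at $x_u$.

\medskip
\noindent {\bf Theorem:} {\it Assume the Taylor-Wiles hypotheses of Section \ref{patching}, and suppose that for each $v\mid p$ the representation $\rho_v$ is semi-stable with pairwise distinct Frobenius eigenvalues. Let $m=\dim\Hom_G(\cF(L(\lambda)),\Pi(\rho))$ be the classical multiplicity. Then
$$\cM_\infty\simeq\cB^{\oplus m},\qquad\mbox{and hence}\qquad \dim\Hom_G(\cF(M),\Pi(\rho))=m\cdot b_u(M)$$
for all $M$ in the block. In particular:
\begin{enumerate}
\item The principal series of weight $ww_0\cdot\lambda$ has an $m$-dimensional space of maps to $\Pi(\rho)$ if $w\geq u$, and no non-zero map otherwise.
\item The completed stalk of the sheaf of overconvergent forms at the classical point is a sum of $m$ dualizing modules. If $m>0$, every overconvergent eigenform at this point is classical if and only if $uw_0$ is a product of distinct simple reflections.
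\item If all $F_v$ equal $\Qp$ and the monodromy is maximal, the locally analytic Steinberg representation has an $m$-dimensional space of maps to $\Pi(\rho)$.
\end{enumerate}}

\medskip
We also determine which Jordan-H\"older factors of the Steinberg representation embed into $\Pi(\rho)$, and how often (Theorem \ref{steinberg}). Throughout we work with one refinement at a time. Extensions between representations attached to different refinements are not considered.

\medskip
{\it Notation:} The coefficient field $K$ is a sufficiently large finite extension of $\Qp$. We denote by $\bG$ a product of general linear groups over $K$, by $\bT\subset\bB$ the diagonal torus and the upper triangular Borel subgroup, and by $\frg,\frt,\frb$ their Lie algebras. The standard basis identifies $\frt$ with its dual. The group $W$ carries the Bruhat order and the length function $\ell$. The zero module counts as Cohen-Macaulay of any dimension. The type of a Cohen-Macaulay local ring $A$ is the minimal number of generators of its dualizing module $\omega_A$. The cyclotomic character $\varepsilon$ has weight $1$.

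\section{The functor $\cB$}\label{recollection}

In this section we recall the deformed category $\cO$ and the variety $X$, and we give a direct description of $\cB$.

Fix a dominant integral weight $\lambda$ and put $\mu_w=ww_0\cdot\lambda$ and $L_w=L(\mu_w)$. Thus $L_{w_0}$ is finite-dimensional and $L_1$ is a Verma module. From now on $\cO$ denotes the block containing these modules. Let $(R,\frm)$ be the completed local ring of $\frt$ at $0$, and let $\tO$ be the deformation of $\cO$ over $R$. It is equivalent to the category of finitely generated modules over a finite $R$-algebra. The objects killed by $\frm$ form $\cO$. Those killed by a power of $\frm$ form the closure $\cO^\infty$ of $\cO$ under extensions of $\frg$-modules, on which $R$ acts through the nilpotent part of the action of $\frt$. A bar on a module or a ring denotes reduction modulo $\frm$.

Let $\Delta_w,\nabla_w\in\tO$ be the deformed Verma module and dual Verma module of highest weight $\mu_w$. They are exchanged by the duality on $R$-free objects. Put $C=R\otimes_{R^W}R$. This is a finite free Gorenstein $R$-algebra. We write $\kappa_1,\kappa_2$ for its two $\frt$-valued coordinates, the first of which defines the $R$-algebra structure. Let $\frp_w\subset C$ be the prime ideal defined by $\kappa_1=w\kappa_2$, so that $C/\frp_w=R$. We use the following facts, cf.\ \cite{So1,So2,Fi,Hum}.

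\begin{itemize}
\item[(O1)] Projective objects have Verma flags. The projective cover $\Xi$ of $L_1$ is self-dual and contains each $\Delta_w$ once. Its flag can be arranged along any total order refining the Bruhat order, with $\Delta_1$ as a quotient. Each $\nabla_w$ is a quotient of $\Xi$, and we fix surjections $\Xi\to\nabla_w$. \smallskip
\item[(O2)] The ring $R$ and the centre of $U(\frg)$ generate an action of $C$ on $\tO$, for which $\frp_w$ kills $\Delta_w$ and $\nabla_w$. We have $\End(\Xi)=C$, and the functor $\bbV=\Hom(\Xi,-)$ to $C$-modules is fully faithful on projectives. \smallskip
\item[(O3)] Let $\frq$ be a prime of $R$ with residue field $k$. The base change of $\tO$ to $k$ is a sum of regular blocks of the category $\cO$ of $\frg\otimes k$, one for each prime of $C$ above $\frq$. The module $\Xi\otimes k$ is the sum of their antidominant projectives, and $\bbV$ is fully faithful on the projectives of each block. For $\frq=0$ the category is semi-simple.
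\end{itemize}

\begin{Lemma}\label{special}
Let $\frn$ be a prime of $C$ above $\frq$, and let $\Delta_w\otimes k$ be the dominant Verma module in the corresponding block. Then $\Xi\otimes_Ck(\frn)\to\nabla_w\otimes_Rk$ is an isomorphism.
\end{Lemma}

\begin{proof}
The map is surjective. Let $\Xi'$ be the summand of $\Xi\otimes k$ in this block. By self-duality it is enough to show that the submodule $\Xi'[\frn]$ killed by $\frn$ has the same length as $\Delta_w\otimes k$. The ring $C'=\End(\Xi')$ is a local factor of $C\otimes k$, so its socle is isomorphic to $k$. The module $\Delta_w\otimes k$ is projective and $\bbV$ sends it to $k$. For each projective $Q$ in the block, (O3) therefore gives
$$\Hom(Q,\Xi'[\frn])=\Hom_{C'}(\bbV Q,C'[\frn])\simeq\Hom_{C'}(\bbV Q,k)=\Hom(Q,\Delta_w\otimes k).$$
Hence the two modules have the same composition factors.
\end{proof}

For a noetherian $C$-algebra $A$, let $\cB_A$ be the right exact functor from $\tO$ to $A$-modules which is given on projectives by
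$$\cB_A(Q)=\Hom_C(\Hom(Q,\Xi),A).$$
Its formation commutes with flat base change in $A$.

\begin{Lemma}\label{unique}
Let $\cM$ be an exact $C$-linear functor from $\tO$ to $A$-modules. For projective $Q$ the natural map $\cM(Q)\to\Hom_C(\Hom(Q,\Xi),\cM(\Xi))$ is bijective. In particular, $\cM(\Xi)\simeq A^m$ implies $\cM\simeq\cB_A^{\oplus m}$. In the same way, an exact $\ov C$-linear functor on $\cO$ is determined by its value on $\ov\Xi$.
\end{Lemma}

\begin{proof}
A presentation $C^b\to C^a\to\Hom(Q,\Xi)\to0$ defines a complex $0\to Q\to\Xi^a\to\Xi^b$. It suffices to show that this complex is exact, which can be tested with $\Hom(Q',-)$ for projective $Q'$. So we need
$$\Hom(Q',Q)=\Hom_C(\Hom(Q,\Xi),\Hom(Q',\Xi)).$$
By (O2) we have $\Hom(Q,\Xi)=\Hom_C(\bbV Q,C)$. As $C$ is Gorenstein, $\Hom_C(-,C)$ is a duality on finitely generated $R$-free $C$-modules. Thus the right hand side equals $\Hom_C(\bbV Q',\bbV Q)=\Hom(Q',Q)$. For $\cO$ one uses (O3) with $\frq=\frm$.
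\end{proof}

Next we turn to the scheme
$$X=\{(g_1\bB,g_2\bB,\psi)\in\bG/\bB\times\bG/\bB\times\frg\mid\Ad(g_i^{-1})\psi\in\frb\mbox{ for }i=1,2\}.$$
Let $\pi$ be its projection to $(\bG/\bB)^2$, and let $\kappa_i:X\to\frt$ be the diagonal part of $\Ad(g_i^{-1})\psi$. We call $\{\psi=0\}$ the zero section. Let $S_w^\circ$ be the $\bG$-orbit of $(\bB,w\bB)$ and $S_w$ its closure. The points of $X_w^\circ=\pi^{-1}(S_w^\circ)$ are said to have position $w$. This set is a vector bundle over $S_w^\circ$ with fibre $\frb\cap\Ad(w)\frb$, and $\kappa_1$ is smooth on it. Let $X_w$ be its closure. On $X_w$ we have $\kappa_1=w\kappa_2$, and $X_w$ meets the zero section in $S_w$. In particular, the point $x_u=(\bB,u\bB,0)$ lies on $X_w$ if and only if $w\geq u$. We need three more facts.

\begin{itemize}
\item[(X1)] The scheme $X$ is a reduced local complete intersection of pure dimension $\dim\frg$. Its irreducible components are the $X_w$. They are Cohen-Macaulay \cite{BR} and normal, see \cite[\S\S2.2--2.3]{BHS3}. \smallskip
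\item[(X2)] Where $\psi$ is regular, $(\kappa_1,\kappa_2):X\to\frt\times_{\frt/W}\frt$ is smooth, being a base change of $\frg^{\rm reg}\to\frt/W$. There $X_w$ is the preimage of the graph $\{\kappa_1=w\kappa_2\}$ and is smooth. \smallskip
\item[(X3)] The set $S_w\setminus S_w^\circ$ is the zero set of a section of a line bundle on $S_w$, namely of the extremal Pl\"ucker coordinate for a regular dominant weight.
\end{itemize}

The fibre $\ov X=\kappa_1^{-1}(0)$ has pure codimension $\dim\frt$. Its irreducible components are the closures $Z_v$ of $\ov X\cap X_v^\circ$, and $Z_{w_0}$ is the zero section. Let $e(w,v)$ be the multiplicity of the scheme $\ov X\cap X_w$ along $Z_v$. Then $e(v,v)=1$, and $e(w,v)=0$ unless $w\geq v$. The following statement is proved in the appendix. Part (ii) is familiar from Springer theory, cf.\ \cite[\S2.4]{BHS3}.

\begin{Proposition}\label{geometry}
(i) Each $X_w$ is regular at all points of codimension at most $2$.

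(ii) For $v\neq w_0$ we have $\sum_w(-1)^{\ell(w)}e(w,v)=0$.

(iii) The variety $X_{w_0}$ is Gorenstein at $x_u$ if and only if $uw_0$ is a product of pairwise distinct simple reflections.
\end{Proposition}

The completed local ring $A=\widehat\cO_{X,x_u}$ is a $C$-algebra via $(\kappa_1,\kappa_2)$, and we put
$$b_u(M)=\dim_K\cB_A(M)\otimes_AK.$$
Bezrukavnikov's functor (\cite{Bez}, see \cite[\S7]{HHS}) is exact and $\ov C$-linear on $\cO$, and it sends $\ov\Xi$ to the structure sheaf of $\ov X$. So if $\cM$ is as in Lemma \ref{unique}, over a flat algebra of this local ring, and $\cM(\Xi)$ is free of rank $m$, then $\cM|_\cO$ is the sum of $m$ copies of the pull-back of Bezrukavnikov's functor. This justifies our notation. We make no other use of \cite{Bez}.

\section{Rigidity of exact functors}\label{rigidity}

In this section we characterize the multiples of $\cB$. Fix $u\in W$ and let $A$ be a power series ring in finitely many variables over $\widehat\cO_{X,x_u}$. The map $\Spec A\to X$ is flat with regular fibres. By (X1) the ring $A$ is a reduced complete intersection. Its irreducible components are given by normal Cohen-Macaulay domains $A_w$, $w\geq u$, obtained by pulling back $X_w$. For the other $w$ we have $A_w=0$. The position of a prime of $A$ is that of its image in $X$.

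Let $\cM$ be a functor from $\tO$ to finitely generated $A$-modules with the following properties:
\begin{enumerate}
\item[(a)] $\cM$ is exact and $C$-linear. \smallskip
\item[(b)] Each $\cM(L_w)$ is Cohen-Macaulay of dimension $\dim A-\dim\frt$. \smallskip
\item[(c)] $\cM(L_{w_0})$ is killed by the ideal of the zero section.
\end{enumerate}
We put $m=\dim_K\cM(L_{w_0})\otimes_AK$.

\begin{Lemma}\label{mcm}
If $M$ is free over $R$, then $\cM(M)$ is a maximal Cohen-Macaulay $A$-module. The action of $A$ on $\cM(\Delta_w)$ and on $\cM(\nabla_w)$ factors through $A_w$.
\end{Lemma}

\begin{proof}
By (a), coordinates on $\frt$ form a regular sequence on $\cM(M)$ with quotient $\cM(\ov M)$. By (b) and induction on the length, this quotient is Cohen-Macaulay of dimension $\dim A-\dim\frt$. This proves the first claim. It follows that $\cM(\Delta_w)$ and $\cM(\nabla_w)$ embed into the sums of their localizations at the minimal primes of the reduced ring $A$. They are killed by $\frp_w$, and $\frp_wA_v\neq0$ for every component $A_v$ with $v\neq w$.
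\end{proof}

For patching functors at crystalline points, the next statement is known by \cite{BHS3}.

\begin{Lemma}\label{rank}
For $w\geq u$, the modules $\cM(\Delta_w)$, $\cM(\nabla_w)$ and $\cM(\Xi)$ have rank $m$ at the generic point of $\Spec A_w$.
\end{Lemma}

\begin{proof}
Over $\Frac R$ we have $\Delta_w\simeq\nabla_w$ and $\Xi\simeq\bigoplus_v\Delta_v$. So the three ranks agree, and we call them $m_w$. For $v\geq u$ the variety $Z_v$ contains $x_u$. Choose a minimal prime $y$ of $\ov A$ above its generic point. The length of $(\ov A_w)_y$ is $e(w,v)$. For a maximal Cohen-Macaulay module over a local domain, the colength of a parameter ideal is its multiplicity, which is proportional to the rank \cite[Thms.~14.8, 17.11]{Ma}. Hence $\cM(\ov\Delta_w)_y$ has length $m_w\,e(w,v)$. The Weyl character formula now yields
\begin{equation}\label{weyl}
{\rm length}\;\cM(L_{w_0})_y=\sum_{w\geq v}(-1)^{\ell(w_0)-\ell(w)}m_w\,e(w,v).
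\end{equation}
By (b) and (c), $\cM(L_{w_0})$ is maximal Cohen-Macaulay over the regular quotient of $A$ defined by the zero section. So it is free of rank $m$ over this ring, and (\ref{weyl}) for $v=w_0$ gives $m_{w_0}=m$. For $v\neq w_0$ the left hand side vanishes. Together with Proposition \ref{geometry}(ii) we obtain $\sum_{w\geq v}(-1)^{\ell(w)}(m_w-m)e(w,v)=0$. As $e(v,v)=1$, descending induction shows that $m_v=m$.
\end{proof}

We come to the central step of the paper.

\begin{Proposition}\label{free}
The $A$-module $\cN=\cM(\Xi)$ is free of rank $m$.
\end{Proposition}

\begin{proof}
We show that $\cN_y$ is free of rank $m$ for every prime $y$ of $A$, by induction on the height of $y$.

Suppose first that the height is at most $2$. Let $\frn$ and $\frq$ be the primes of $C$ and $R$ below $y$, and let $w$ be as in Lemma \ref{special}. By that lemma, the kernel of the surjection $\Xi/\frn\Xi\to\nabla_w/\frq\nabla_w$ is killed by an element of $R\setminus\frq$. So (a) gives
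$$\cN\otimes_Ak(y)\simeq\cM(\nabla_w)\otimes_Ak(y).$$
The ring $(A_w)_y$ is zero or regular by Proposition \ref{geometry}(i). By Lemmas \ref{mcm} and \ref{rank} and the Auslander-Buchsbaum formula, $\cM(\nabla_w)_y$ is isomorphic to $(A_w)_y^m$. Hence there is a surjection $A_y^m\to\cN_y$. It is bijective at all minimal primes by Lemma \ref{rank}. As $A_y$ is reduced, it is an isomorphism.

Now suppose that $y$ has height at least $3$. By induction, $\cN$ is locally free of rank $m$ on $U=\Spec A_y\setminus\{y\}$. Let $v$ be the position of $y$. Then $(A_w)_y=0$ unless $w\geq v$, and $(A_v)_y$ is regular because $X_v^\circ$ is smooth and open in $X_v$. Thus $\cM(\nabla_v)_y$ is free of rank $m$ over $(A_v)_y$. We lift a basis along the surjection $\cN_y\to\cM(\nabla_v)_y$ and get a map
$$\phi:A_y^m\to\cN_y.$$
Let $D\subset U$ be the zero set of $\det\phi$. We claim that $D\cap\Spec(A_w)_y$ is empty for all $w\geq v$, and we prove this by induction on $\ell(w)$.

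Let $z\in U\cap\Spec(A_v)_y$. The composite
$$k(z)^m\to\cN\otimes k(z)\to\cM(\nabla_v)\otimes k(z)$$
is bijective and the middle term has dimension $m$. So $z\notin D$, which settles the case $w=v$.

Let $w>v$ and assume that $D$ meets $\Spec(A_w)_y$. As $D$ is locally defined by one equation, the intersection contains a prime $z$ of height at most $1$. By (X3) there is an $f\in A_w$ which vanishes exactly at the primes of position $<w$. In particular it vanishes at $y$. Let $z'\subset y$ be a prime of $A_w$ which is minimal over $z+(f)$. Since $A$ is catenary and equidimensional, $z'$ has height at most $2$. Therefore $z'\in U$, and $z'\in D$ because $D$ is closed in $U$. But $z'$ has some position $w'<w$, so it lies in $\Spec(A_{w'})_y$. This contradicts the induction hypothesis and proves the claim.

Thus $\phi$ is an isomorphism over $U$. Both $A_y^m$ and $\cN_y$ have depth at least $2$, so they agree with their modules of sections over $U$. Hence $\phi$ is an isomorphism.
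\end{proof}

Let $I_w\subset A_w$ be the image of the ideal $\bigcap_{v<w}\ker(A\to A_v)$. We can now state the main result of this section.

\begin{Theorem}\label{rigid}
Every functor satisfying (a), (b) and (c) is isomorphic to $\cB_A^{\oplus m}$. For $w\geq u$ we have
$$\cM(\nabla_w)\simeq A_w^m,\qquad\cM(\Delta_w)\simeq\omega_{A_w}^m,\qquad\cM(L_w)\simeq(I_w\ov A_w)^m,$$
and for all other $w$ these three modules vanish.
\end{Theorem}

\begin{proof}
The first assertion follows from Proposition \ref{free} and Lemma \ref{unique}, and the vanishing from Lemma \ref{mcm}. Let $w\geq u$. The surjection $A_w^m=\cN\otimes A_w\to\cM(\nabla_w)$ is bijective, since the target has rank $m$ over the domain $A_w$.

Dualizing $\Xi\to\nabla_w$ gives an embedding $\Delta_w\to\Xi$ with $R$-free cokernel. Its image lies in $\Xi[\frp_w]$ and agrees with it over $\Frac R$, so $\Delta_w=\Xi[\frp_w]$. By exactness, $\cM(\Delta_w)=A[\frp_w]^m$. As $A$ is reduced, $A[\frp_w]$ is the ideal of elements vanishing on all other components. This is $\Hom_A(A_w,A)$, which is $\omega_{A_w}$ because $A$ is Gorenstein.

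Finally let $\Xi_{\leq w}$ and $\Xi_{<w}$ be the images of $\Xi$ in $\bigoplus_{v\leq w}\nabla_v$ and $\bigoplus_{v<w}\nabla_v$. A torsion-free quotient of $\Xi$ is determined by its base change to $\Frac R$. So these are two consecutive quotients in a Verma flag as in (O1), and the kernel of $\Xi_{\leq w}\to\Xi_{<w}$ is isomorphic to $\Delta_w$. For $v<w$ the weight $\mu_w$ does not occur in $\nabla_v$. Hence this kernel maps onto the highest weight space of $\nabla_w$, and its image in $\ov\nabla_w$ is $L_w$. The functor $\cM$ preserves kernels and images, and it turns $\Xi\to\nabla_v$ into $A^m\to A_v^m$. The formula for $\cM(L_w)$ follows.
\end{proof}

\section{Semi-stable points of the trianguline variety}\label{local}

In this section we show that $X$ is a local model at semi-stable points. For crystalline points the results are those of \cite[\S3]{BHS3}, whose outline we follow. The new point is the formal smoothness when $N\neq0$.

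Let $L/\Qp$ be a finite extension with residue field of order $q=p^f$, and let $\bG=\prod_{\tau:L\to K}\GL_n$. Let $r$ be an $n$-dimensional semi-stable representation of the Galois group of $L$ with weights $h=(h_{\tau,1}<\dots<h_{\tau,n})_\tau$. We assume:

\smallskip
\begin{itemize}
\item[(G)] The eigenvalues $\varphi_1,\dots,\varphi_n\in K$ of $\varphi^f$ on $D_{\rm st}(r)$ are pairwise distinct. If $\varphi_j=q\varphi_i$, then $N$ is non-zero on the $\varphi_j$-eigenspace.
\end{itemize}
\smallskip

\noindent For crystalline $r$ this is the usual condition $\varphi_j/\varphi_i\notin\{1,q\}$ for $i\neq j$. An ordering of the eigenvalues is a refinement if the flag which it defines is $N$-stable. We record an ordering by the tuple $\chi=(\chi_1,\dots,\chi_n)$ of unramified characters of $L^\times$ which send a uniformizer to $\varphi_1,\dots,\varphi_n$. Fix a refinement $\chi$, and let $u$ be the position of the pair formed by its flag and the Hodge flag.

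Let $\Lambda$ be an artinian local $K$-algebra with residue field $K$, and let $r_\Lambda$ be a lifting of $r$. Write $D_\Lambda$ for its $(\varphi,\Gamma)$-module over the Robba ring $\cR_\Lambda$. We recall some facts from \cite[\S\S3.1--3.3, 3.5, 3.7]{BHS3} which need no genericity. Fontaine's module $D_\pdR(r_\Lambda)$ depends only on $D_\Lambda[1/t]$. It is free of rank $n$ over $L\otimes_{\Qp}\Lambda$ and carries a nilpotent operator $\nu$, which vanishes exactly when $r_\Lambda$ is de Rham. The $(\varphi,\Gamma)$-stable lattices in $D_\Lambda[1/t]$ correspond to $\nu$-stable filtrations of $D_\pdR(r_\Lambda)$, and $D_\Lambda$ corresponds to the Hodge filtration. If $\nu$ acts on the graded pieces of the Hodge flag by $\kappa_2=(\kappa_{2,\tau,j})$, then the $\tau$-component of the Sen polynomial of $r_\Lambda$ is
\begin{equation}\label{sen}
\prod\nolimits_j(Y-h_{\tau,j}-\kappa_{2,\tau,j}).
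\end{equation}
This fixes the sign of $\nu$.

Let $D^0_\Lambda\subset D_\Lambda[1/t]$ be the lattice belonging to the filtration concentrated in degree $0$. Its formation is exact in $D_\Lambda[1/t]$. A deformation of $D=D_K$ is thus the same as a deformation of $D^0$ together with a $\nu$-stable lift of the Hodge flag. This point of view appears in \cite{Wu}. Under Berger's equivalence \cite{Be}, $D^0$ corresponds to $D_{\rm st}(r)$ with the trivial filtration. So the refinement gives a triangulation $D^0_\bullet$ with graded pieces $\cR_K(\chi_i)$.

As the $\chi_i$ are smooth and distinct, $D^0_\bullet$ has at most one lift to $D^0_\Lambda$, and the existence of a lift is a relatively representable condition, cf.\ \cite[\S2.3]{BC}, \cite[\S2]{Na}. It defines a quotient $R_{r,\chi}$ of the universal lifting ring $R_r$. Let $\chi^{\rm un}$ be the parameter of the universal triangulation. This triangulation induces a second $\nu$-stable flag of $D_\pdR$, on whose graded pieces $\nu$ acts by $\kappa_1=\wt(\chi^{\rm un})$. The pair $(\kappa_1,\kappa_2)$ makes $R_{r,\chi}$ a $C$-algebra.

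\begin{Proposition}\label{model}
Some power series ring over $R_{r,\chi}$ is isomorphic, as a $C$-algebra, to a power series ring over $\widehat\cO_{X,x_u}$. The zero section corresponds to the semi-stable liftings, and $\dim R_{r,\chi}=n^2+[L:\Qp]\frac{n(n+1)}2$.
\end{Proposition}

\begin{proof}
Let $\cE$ be the $(\varphi,\Gamma)$-module of endomorphisms of $D^0$ which preserve $D^0_\bullet$. It is a successive extension of the $\cR_K(\chi_i\chi_j^{-1})$, $i\leq j$. The group $H^2(\cR_K(\delta))$ can be non-zero only if all weights of $\delta$ are positive \cite[Prop.~6.2.8]{KPX}, so $H^2(\cE)=0$. Hence deformations of the pair $(D^0,D^0_\bullet)$ are unobstructed. Their tangent space is $H^1(\cE)$, and the Euler characteristic formula gives
\begin{equation}\label{euler}
\dim H^1(\cE)=\dim H^0(\cE)+\dim\frb.
\end{equation}
Choose a basis of $D_\pdR(r)$ in which the two flags are $(\bB,u\bB)$. For a deformation over the dual numbers $K[\epsilon]$ we have $\nu=\epsilon\nu'$ with $\nu'\in\frb$. We claim that the resulting linear map $H^1(\cE)\to\frb$ is surjective.

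Join $i$ and $j$ if $\varphi_j=q\varphi_i$. This graph is a disjoint union of chains, say of $c$ chains. They decompose $D_{\rm st}(r)$, so $\dim H^0(\cE)\geq c$. A deformation in the kernel of our map is de Rham. By \cite{Be} it comes from a deformation of the $(\varphi,N)$-module $D_{\rm st}(r)$: the filtration is trivial, and inertia acts unipotently through a finite group, hence trivially. Such a deformation splits into eigenspaces of $\varphi^f$, with eigenvalues $\varphi_i(1+a_i\epsilon)$. By (G), the operator $N$ is an isomorphism along each edge of the graph. So $a_i$ is constant on each chain, and the deformation is determined by these $c$ constants. The kernel thus has dimension at most $c$, and the claim follows from (\ref{euler}).

Let $Y^0$ be the groupoid of deformations of $(D^0,D^0_\bullet)$ together with a lift of the chosen basis. The first flag and $\nu$ define a morphism from $Y^0$ to the completion of $\widetilde\frg=\{(g\bB,\psi)\mid\Ad(g^{-1})\psi\in\frb\}$ at $(\bB,0)$. It is surjective on tangent spaces: changes of basis give the directions along $\bG/\bB$, and the claim gives the others. As $Y^0$ is unobstructed, the morphism is formally smooth. Adding a $\nu$-stable lift of the Hodge flag amounts to base change along $X\to\widetilde\frg$. Passing from deformations of $D$ to liftings of $r$ is formally smooth as well. Hence the functor of points of $R_{r,\chi}$ together with a lift of the basis is formally smooth over the completion of $X$ at $x_u$. It is represented by a power series ring over $R_{r,\chi}$, which proves the first assertion.

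The zero section is defined by $\nu=0$. De Rham liftings of $r$ are semi-stable, and by (G) the refinement lifts to each of them. So this locus is the space of semi-stable liftings, which has dimension $n^2+[L:\Qp]\frac{n(n-1)}2$ by \cite[Thm.~3.3.4]{Ki}. Its codimension is $\dim\frt=n[L:\Qp]$.
\end{proof}

For $N\neq0$ the finer morphism of \cite[Thm.~3.4.4]{BHS3}, which also records $\chi^{\rm un}$, is not formally smooth, because de Rham deformations reach only $c<n$ unramified directions. A modified local model is used in \cite{He}, where smoothness is said to fail for the coarser morphism, too. The computation above shows that under (G) it does not.

Let $X_\tri$ be the trianguline variety of the reduction of $r$ \cite{BHS1}. It is a reduced closed subspace of the space of pairs $(r',\delta)$, with $r'$ a lifting and $\delta$ a character of $(L^\times)^n$. We write $z^k$ for the algebraic character of weight $k$.

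\begin{Proposition}\label{tri}
Let $\chi$ be any ordering of the eigenvalues, let $w\in W$, and suppose that $y=(r,z^{w(h)}\chi)$ lies on $X_\tri$. Then $\chi$ is a refinement, and $R_r\to\widehat\cO_{X_\tri,y}$ factors through $R_{r,\chi}$. Over $\widehat\cO_{X_\tri,y}$ we have $\delta=z^{w(h)}\chi^{\rm un}$ and $\kappa_1=w\kappa_2$.
\end{Proposition}

\begin{proof}
We argue as in \cite[Prop.~3.7.2]{BHS3}. Let $U$ be an affinoid neighbourhood of $y$. By \cite[Cor.~6.3.10]{KPX} there is a proper birational map $U'\to U$ such that, after inverting $t$, the $(\varphi,\Gamma)$-module over $U'$ has a filtration whose graded pieces are locally isomorphic to $\cR_{U'}(\delta_i)[1/t]$. Let $y'$ be a point above $y$ and $\Lambda$ an artinian quotient of $\cO_{U',y'}$. The filtration specializes to $D_\Lambda[1/t]$. The character $\chi_\Lambda=z^{-w(h)}\delta_\Lambda$ lifts $\chi$, so the lattice of $\cR_\Lambda(\delta_{\Lambda,i})[1/t]$ with trivial filtration is $\cR_\Lambda(\chi_{\Lambda,i})$. By exactness, $D^0_\Lambda$ has a triangulation with parameter $\chi_\Lambda$.

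Taking for $\Lambda$ the residue field, we get a $(\varphi,N)$-stable flag with the ordering $\chi$. So $\chi$ is a refinement, and in general the triangulation of $D^0_\Lambda$ lifts $D^0_\bullet$. By uniqueness of lifts, the formation of $R_{r,\chi}$ commutes with finite extensions of $K$. Hence $R_r\to\Lambda$ factors through $R_{r,\chi}$ and sends $\chi^{\rm un}$ to $\chi_\Lambda$. As $U$ is reduced, the theorem on formal functions shows that $\widehat\cO_{U,y}$ embeds into the product of all these rings $\Lambda$. This gives the factorization and the formula for $\delta$.

On $X_\tri$ the Sen polynomial has $\tau$-component $\prod_i(Y-\wt_\tau(\delta_i))$ \cite[Prop.~2.9]{BHS1}, and $\wt(\delta)=w(h)+\kappa_1$. Since the $h_{\tau,j}$ are distinct, comparison with (\ref{sen}) gives $\kappa_1=w\kappa_2$.
\end{proof}

\section{The patching functor}\label{patching}

This section contains the proof of the main theorem. The setting is that of \cite[\S5]{BHS3} and \cite[\S5]{HHS}. Let $F/F^+$ be a CM extension in which all places above $p$ split. Consider a unitary group in $n$ variables for $F/F^+$ which is compact at infinity, a sufficiently small tame level, and an automorphic residual representation $\ov\rho$. The Taylor-Wiles hypotheses are the following:
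\begin{itemize}
\item $p>2$, the extension $F/F^+$ is unramified at all finite places, and $\zeta_p\notin F$;
\item the group is quasi-split at all finite places, and the level is hyperspecial at the inert ones;
\item $\ov\rho$ is absolutely irreducible, and its restriction to $F(\zeta_p)$ has adequate image.
\end{itemize}
Write $F_v$ for the completion at a place $v\mid p$ of $F^+$, and put $G=\prod_{v\mid p}\GL_n(F_v)$ and $\bG=\prod_{v,\tau}\GL_n$. Let $T$, $B$, $B^-$ be the diagonal, upper and lower triangular subgroups of $G$, and $\delta_B$ the modulus character.

Patching \cite{CEGGPS,BHS1} provides a ring $R_\infty$ and a Banach representation $\Pi_\infty$ of $G$ with an action of $R_\infty$. The ring $R_\infty$ is a power series ring over the completed tensor product of the lifting rings at $p$ and of a ring $R^p$ coming from the other bad places. There is an ideal $\fra\subset R_\infty$, generated by the $d$ patching variables, such that $\Pi_\infty[\fra]$ is the $\ov\rho$-part of completed cohomology.

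Let $x$ be a $K$-point of $\Spec R_\infty[1/p]$, with maximal ideal $\frm_x$ and local Galois representations $\rho_v$. Put $\Pi_x=\Pi_\infty[\frm_x]^\an$. We assume:

\smallskip
\begin{itemize}
\item[(H)] The ring $R^p[1/p]$ is regular at $x$. For $v\mid p$, the representation $\rho_v$ is semi-stable with regular weights and satisfies (G).
\end{itemize}
\smallskip

\noindent If $x$ comes from an automorphic $\rho$ as in the introduction, then $\Pi_x=\Pi(\rho)$ and (H) holds. Indeed, all Weil-Deligne representations of $\rho$ are pure \cite{Ca1,Ca2}. Away from $p$ this gives the regularity, cf.\ \cite[Lemma 1.3.2]{BLGGT}. At $p$, purity forces two Jordan blocks of $N$ with eigenvalues in the same $q^{\mathbb Z}$-orbit to share an eigenvalue. So distinctness of the eigenvalues implies (G). The points considered in \cite[Thm.~1.4]{HHS} are automorphic by \cite[Thm.~1.1]{BHS3}, for any $n$.

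Let $h$ be the collection of weights at $p$, and put $\lambda=w_0(h)+(0,1,\dots,n-1)$. Then $\mu_w=w(h)+(0,1,\dots,n-1)$. Fix a refinement $\chi$ at each $v\mid p$, with total position $u\in W$, and let $\eta$ be the character $(\chi_1,\chi_2|\cdot|,\dots,\chi_n|\cdot|^{n-1})$ of $T$. For $M\in\cO$ let $M^-$ be the sum of the weight spaces of $\Hom_K(M,K)$, and set
$$\cF(M)=\cF^G_{B^-}(M^-,\eta),$$
with the functor $\cF^G_{B^-}$ of \cite{OSt}. The functor $\cF$ is exact and covariant. It sends $\ov\nabla_w$ to the principal series $\Ind^G_{B^-}(\mu_w\eta)$ and $L(\lambda)$ to a locally algebraic representation.

Let $U_0$ be the group of integral points of the unipotent radical of $B$. For $M\in\cO^\infty$, the space $\Hom_\frg(M,\Pi_\infty^\an)^{U_0}$ carries a Hecke action of the monoid of elements of $T$ which contract $U_0$. By definition, $\cM_\infty(M)$ is the dual of the subspace of vectors which are killed by a power of $\frm_x$ and are generalized eigenvectors for $\eta\delta_B$. It is a module over the completion $\widehat R_x$ of $R_\infty[1/p]$ at $x$, with a commuting action of $T$. We use the following known properties, none of which requires $\rho_v$ to be crystalline.

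\begin{itemize}
\item[(P1)] The functor $\cM_\infty$ is exact on $\cO^\infty$, and its values are finitely generated Cohen-Macaulay $\widehat R_x$-modules of dimension $d$ \cite[Thm.~3.14, Prop.~3.17, \S6.1]{HHS}. We extend it to $\tO$ by $\cM_\infty(M)=\varprojlim_k\cM_\infty(M/\frm^kM)$. By the Artin-Rees lemma the extension is exact, and its values are finitely generated over $\widehat R_x\widehat\otimes R$, cf.\ \cite[Prop.~6.5]{HHS}. \smallskip
\item[(P2)] The dual of Emerton's Jacquet module $J_B(\Pi_\infty^\an)$ defines a coherent sheaf. Its schematic support, the patched eigenvariety, is reduced of pure dimension $d+\dim\frt$. Write characters of $T$ as $\delta_B\cdot(\delta_1,\delta_2\varepsilon,\dots,\delta_n\varepsilon^{n-1})$. Then this support is a union of irreducible components of the product of the trianguline varieties, the generic fibre of $R^p$ and a polydisc \cite[\S3]{BHS1}. By the universal property of Verma modules, $\cM_\infty(\Delta_w)$ is the completed stalk of the sheaf at $(x,\mu_w\eta\delta_B)$, with the action of $T$ twisted by $\mu_w^{-1}$. \smallskip
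\item[(P3)] The ring $R_\infty$ acts on $\cM_\infty(L(\lambda))$ through its quotient which is semi-stable of weights $h$ at $p$. Indeed, the vectors in question are Iwahori-equivariant maps $L(\lambda)\to\Pi_\infty$, and the space of these is patched from classical forms of weight $\lambda$ and Iwahori level, cf.\ \cite[\S4]{CEGGPS}. \smallskip
\item[(P4)] For $M\in\cO$, the space $\Hom_G(\cF(M),\Pi_x)$ is the $\eta\delta_B$-eigenspace of $\Hom_\frg(M,\Pi_x)^{U_0}$, see \cite[Thm.~4.3]{Br} and \cite[\S5.2]{BHS3}. This holds for every smooth character $\eta$.
\end{itemize}

Let $A_\infty$ be the quotient of $\widehat R_x$ obtained by replacing each $R_{\rho_v}$, $v\mid p$, by $R_{\rho_v,\chi}$. By (H) and Proposition \ref{model}, some power series ring $A$ over $A_\infty$ is of the kind considered in Section \ref{rigidity}. The rings $R_{\rho_v,\chi}$ have the same dimension as the trianguline varieties, so $\dim A_\infty=d+\dim\frt$ by (P2). We write $A_{\infty,w}$ for the component of $A_\infty$ which corresponds to $A_w$.

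\begin{Theorem}\label{main}
Assume {\rm (H)} and let $m=\dim\Hom_G(\cF(L(\lambda)),\Pi_x)$. Then $\cM_\infty$ takes values in $A_\infty$-modules, and there is an isomorphism of functors on $\tO$
$$\cM_\infty\simeq\cB_{A_\infty}^{\oplus m}.$$
The formulas of Theorem \ref{rigid} hold over $A_\infty$, and $\dim\Hom_G(\cF(M),\Pi_x)=m\cdot b_u(M)$ for all $M\in\cO$.
\end{Theorem}

\begin{proof}
Let $\eta^{\rm un}:T\to A_\infty^\times$ be obtained from $\chi^{\rm un}$ as $\eta$ is from $\chi$. Consider the following statements about $M\in\tO$:
\begin{enumerate}
\item $\widehat R_x$ acts on $\cM_\infty(M)$ through $A_\infty$;
\item $T$ acts on it through $\eta^{\rm un}\delta_B$;
\item the action of $C$ on it by functoriality is the action through $C\to A_\infty$.
\end{enumerate}
For $M=\Delta_w$, (1) and (2) follow from (P2) and Proposition \ref{tri}. The action of $R$ by functoriality is given by the weight of the character on the eigenvariety minus $\mu_w$, which is $\wt(\chi^{\rm un})=\kappa_1$. Both actions of $C$ kill $\frp_w$, the second one by Proposition \ref{tri}. As $C/\frp_w=R$, we get (3).

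By exactness, the three statements pass to subobjects and quotients. By (O3) for $\frq=0$, every projective embeds into a finite sum of modules $\Delta_w$. Hence they hold for all $M$.

It follows that $\cM_\infty\otimes_{A_\infty}A$ satisfies condition (a) of Section \ref{rigidity}. It satisfies (b) by (P1), and (c) by (P3) and Proposition \ref{model}. By (2) and (P4), the fibre $\cM_\infty(M)\otimes K$ is dual to $\Hom_G(\cF(M),\Pi_x)$ for $M\in\cO$, so the two meanings of $m$ agree. By Proposition \ref{free} and faithful flatness, $\cM_\infty(\Xi)$ is free of rank $m$ over $A_\infty$. Lemma \ref{unique} gives the isomorphism, and the proof of Theorem \ref{rigid} applies to $A_\infty$ without change. The last formula holds because $\cB$ commutes with flat base change.
\end{proof}

\begin{Corollary}\label{consequences}
Let $m>0$ and $w\geq u$. (For the other $w$, the eigenspace and the spaces of homomorphisms below vanish.)

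(i) The space $\Hom_G(\Ind^G_{B^-}(\mu_w\eta),\Pi_x)$ has dimension $m$.

(ii) The $\mu_w\eta\delta_B$-eigenspace of $J_B(\Pi_x)$ has dimension $m$ times the type of $X_w$ at $x_u$. For $w=w_0$ it consists of locally algebraic vectors if and only if $uw_0$ is a product of pairwise distinct simple reflections.

(iii) If $\fra\subset\frm_x$, then the completed stalk at $(x,\mu_w\eta\delta_B)$ of the sheaf of overconvergent forms is a sum of $m$ copies of the dualizing module of the eigenvariety.

(iv) The dimension of $\Hom_G(\cF(L_w),\Pi_x)$ is $m$ times the minimal number of generators of $I_w\ov A_w$. This number is at least the type of the Schubert variety $\ov{\bB w\bB/\bB}$ at $u\bB$.
\end{Corollary}

\begin{proof}
The dimension formulas are the cases $M=\ov\nabla_w$, $\ov\Delta_w$ and $L_w$ of the theorem. In (ii) the locally algebraic vectors form a subspace of dimension $m$, so Proposition \ref{geometry}(iii) applies.

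The stalk in (iii) is $\cM_\infty(\Delta_w)/\fra=(\omega_{A_{\infty,w}}/\fra)^m$, and the eigenvariety has dimension $\dim\frt$. So the $d$ generators of $\fra$ are part of a system of parameters of the Cohen-Macaulay ring $A_{\infty,w}$. Hence $\omega_{A_{\infty,w}}/\fra$ is the dualizing module of $A_{\infty,w}/\fra$. It is faithful, so this ring is the completed local ring of the eigenvariety.

For the bound in (iv), restrict functions to the zero section $S_w\subset\ov X\cap X_w$. This maps $I_w\ov A_w$ into the ideal of the reduced boundary $S_w\setminus S_w^\circ$. The map is onto, since a function on $(\bG/\bB)^2$ which vanishes on all $S_v$, $v<w$, pulls back to an element of $I_w$. The ideal of the boundary is locally isomorphic to the dualizing sheaf of $S_w$ \cite[Thm.~4.2]{Ra}, and $S_w$ is a fibre bundle over $\bG/\bB$ with the Schubert variety as its fibre.
\end{proof}

\begin{Example}
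We look at a single factor $\GL_n$ of $\bG$.

a) For $n=3$, only the position $u=1$ gives non-classical eigenforms, in agreement with \cite[Thm.~1.2]{HHS}. For $n=4$, there are $13$ products of distinct simple reflections, so non-classical eigenforms occur in exactly $11$ of the $24$ positions.

b) Let $n\geq5$. The cone of $2\times(n-2)$ matrices of rank at most $1$ is a neighbourhood of the $\bB$-fixed point in a Schubert variety of the Grassmannian of planes. By the Eagon-Northcott resolution it has type $n-3$. Let $w$ describe the preimage of this Schubert variety in $\bG/\bB$. If $u=1$, then $\Hom_G(\cF(L_w),\Pi_x)$ has dimension at least $(n-3)m$. So at such a point the multiplicities in the locally analytic socle are not all equal to the classical one.
\end{Example}

\section{The locally analytic Steinberg representation}

Suppose now that $F_v=\Qp$ for all $v\mid p$, so that $G$ is split and \cite{OSch} applies. We keep (H) and assume that $N^{n-1}\neq0$ at each $v\mid p$. Then there is only one refinement. It satisfies $\varphi_{i+1}=p\varphi_i$, so $\eta$ extends to a character of $G$.

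For a set $I$ of simple roots, let $P_I\supset B^-$ be the attached parabolic subgroup. Let $V_I(\lambda)$ be the algebraic representation of its Levi factor with highest weight $\lambda$. The locally analytic Steinberg representation is
$$V(\lambda,\eta)=\Ind^G_{B^-}(\lambda\eta)\Big/\sum_{I\neq\emptyset}\Ind^G_{P_I}(V_I(\lambda)\otimes\eta).$$
In the notation of \cite{OSch} it is $V^G_{B^-}(-\lambda)\otimes\eta$. For $w\in W$ let $P_I$ be maximal for $L_w^-$. For $J\subset I$ let $v^{P_I}_{P_J}$ be the smooth generalized Steinberg representation of the Levi factor, and put
$$\cF(w,J)=\cF^G_{P_I}(L_w^-,v^{P_I}_{P_J}\otimes\eta).$$
These representations are irreducible, and every Jordan-H\"older factor of $V(\lambda,\eta)$ is among them. By \cite[\S2]{OSch}, the factors of $\cF(L_w)$ are the $\cF(w,J)$, each occurring once, and $\cF(w,\emptyset)$ is a quotient. Moreover, the factors of $\Ind^G_{P_{I'}}(V_{I'}(\lambda)\otimes\eta)$ all satisfy $J\supset I'$.

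\begin{Theorem}\label{steinberg}
We have $\dim\Hom_G(V(\lambda,\eta),\Pi_x)=m$ and
$$\dim\Hom_G(\cF(w,J),\Pi_x)=\begin{cases}m\cdot b_u(L_w)&\mbox{if }J=\emptyset,\\ 0&\mbox{otherwise.}\end{cases}$$
If $m>0$, then $\cF(w,J)$ embeds into $\Pi_x$ if and only if $J=\emptyset$ and $w\geq u$.
\end{Theorem}

\begin{proof}
Let $J\neq\emptyset$. The representation $v^{P_I}_{P_J}\otimes\eta$ is a quotient of a smooth principal series $i^{P_I}_{B^-}(\eta')$ with the same cuspidal support. So $\eta'$ is attached to some ordering $\chi'$ of the Frobenius eigenvalues. We have $\chi'\neq\chi$, because the only irreducible quotient of $i^{P_I}_{B^-}(\eta)$ is the one with $J=\emptyset$. Now $\cF(w,J)$ is a quotient of $\cF^G_{B^-}(\ov\Delta_w^{\,-},\eta')$. By (P4), an embedding into $\Pi_x$ would give a point $(x,\mu_w\eta'\delta_B)$ of the patched eigenvariety. By (P2) and Proposition \ref{tri}, $\chi'$ would be a second refinement, which is impossible.

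Consequently, a representation of finite length whose factors all have $J\neq\emptyset$ admits no non-zero map to $\Pi_x$. This applies to the kernels of $\cF(L_w)\to\cF(w,\emptyset)$ and of $\Ind^G_{B^-}(\lambda\eta)\to V(\lambda,\eta)$. The assertions now follow from Theorem \ref{main} and Corollary \ref{consequences}.
\end{proof}

\section{Appendix}

In this appendix we prove Proposition \ref{geometry}. We may assume that the ground field is algebraically closed. The following criterion comes from the tangent space bound of \cite[Prop.~2.5.3]{BHS3}.

\begin{Lemma}\label{tangent}
Let $u\leq w$. If $S_w$ is smooth and the fixed space of $wu^{-1}$ in $\frt$ has codimension $\ell(w)-\ell(u)$, then $X_w$ is smooth at $x_u$.
\end{Lemma}

\begin{proof}
A tangent vector consists of a tangent vector of $S_w$ and an element of $\frb\cap\Ad(u)\frb$. The equation $\kappa_1=w\kappa_2$ forces the diagonal part of this element to be fixed by $wu^{-1}$. So the tangent space has dimension at most
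$$(\ell(w_0)+\ell(w))+(\ell(w_0)-\ell(u))+(\dim\frt-\ell(w)+\ell(u))=\dim\frg.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{geometry}]
(i) First let $\bG=\GL_n$ with $n\leq3$. All $S_w$ are smooth, and Lemma \ref{tangent} applies to every pair $u\leq w$, except for $(1,w_0)$ when $n=3$. The singular locus of $X_w$ is closed and is stable under $\bG$ and under scaling of $\psi$. So if it contains a point of position $u$, it contains $x_u$. Hence all $X_w$ are smooth for $n\leq2$, and for $n=3$ their singular points lie in $X_1\simeq\widetilde\frg$. Let $\frz$ be the centre of $\frg$. The set $X_1\cap\kappa_1^{-1}(\frz)$ is irreducible, and $\psi$ is regular at its generic point. By (X2) we conclude for $n=3$ that no $X_w$ is singular at a generic point of $\kappa_1^{-1}(\frz)$.

In general, let $y\in X_w$ have codimension at most $2$. Let $\bH$ be a block diagonal Levi subgroup whose block sizes are the multiplicities of the eigenvalues of $\psi$ at $y$. Let $\frh^\circ\subset\frh$ be the open set where, in each factor of $\bG$, different blocks have no common eigenvalue. The conjugation map $\bG\times\frh^\circ\to\frg$ is smooth, and its image contains the image of $y$. For $\psi\in\frh^\circ$, over any base ring, the projections to the blocks are polynomials in $\psi$. So a $\psi$-stable flag is given by a stable flag in each block and a locally constant shuffle. Hence the pull-back of $X$ to $\bG\times\frh^\circ$ is a disjoint union of open subsets of $\bG\times X^\bH$, where $X^\bH$ is the analogue of $X$ for $\bH$.

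Choose a point $y'$ above $y$ of the same codimension. The pull-back of $X_w$ is normal, so near $y'$ it is a single irreducible component of $\bG\times X^\bH$. At $y'$ each block has only one eigenvalue. Thus $y'$ lies in $\bG\times\kappa_1^{-1}(\frz_\frh)$, where $\frz_\frh$ is the centre of $\frh$. This set has pure codimension equal to the semi-simple rank of $\bH$, which is therefore at most $2$. If all blocks have size at most $2$, then all components of $X^\bH$ are smooth. Otherwise one block has size $3$, the others have size $1$, and $y'$ is a generic point of $\bG\times\kappa_1^{-1}(\frz_\frh)$. This case was treated above.

(ii) As $v\neq w_0$, there is a simple root $\alpha$ with $v^{-1}\alpha>0$. The first flag has a subquotient of rank $2$ belonging to $\alpha$. Let $X'\subset X$ be the open set where $\psi$ is not a scalar on this subquotient. It contains the generic point of $Z_v$, since the root space of $\alpha$ lies in $\frb\cap\Ad(v)\frb$. Let $a$ be the eigenvalue of $\psi$ on the given line in the subquotient. On $X'$ the image of $\psi-a$ is again a stable line, and exchanging the two lines defines an involution of $X'$. It replaces $\kappa_1$ by $s_\alpha\kappa_1$ and preserves $\kappa_2$. So it preserves the subscheme $\ov X\cap X'$ and exchanges $X_w\cap X'$ with $X_{s_\alpha w}\cap X'$. The two lines coincide at every point of $\ov X\cap X'$, so the generic point of $Z_v$ is fixed. Thus $e(w,v)=e(s_\alpha w,v)$, and the alternating sum vanishes.

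(iii) If $uw_0$ is a product of distinct simple reflections, then $X_{w_0}$ is smooth at $x_u$ by Lemma \ref{tangent}. Otherwise a reduced word for $uw_0$ repeats a letter $s$. Between two consecutive occurrences there is a letter $s'$ which does not commute with $s$. So the reflection $s_\beta=ss's$, with $\beta>0$, satisfies $s_\beta\leq uw_0$. Put $v=s_\beta w_0$. Then $v\geq u$, while $v\leq sw_0$ and $v\leq s'w_0$.

Let $I\subset\cO_{X_{w_0}}$ be the image of the ideal of functions vanishing on all other components of $X$. By (X1) it is locally isomorphic to the dualizing sheaf. Near $\pi(x_u)$, let $f$ be the product of equations of the divisors $S_{s''w_0}\subset(\bG/\bB)^2$, where $s''$ runs through the simple reflections. Then $f\in I$, and restriction to the zero section maps $I$ into $(f)$. So if $X_{w_0}$ is Gorenstein at $x_u$, then $f$ generates $I$ there.

Let $\xi$ be the generic point of the subbundle $\{\beta(\kappa_1)=0\}$ of $X_v^\circ$. It specializes to $x_u$. As $v^{-1}\beta>0$, the element $\psi$ is regular at $\xi$. Only the graphs of $v$ and $w_0$ pass through the image of $\xi$ in $\frt\times_{\frt/W}\frt$, and their intersection is defined by $\beta(\kappa_1)=0$. By (X2), the local ring of $X_{w_0}$ at $\xi$ is a discrete valuation ring with maximal ideal $I_\xi$. But the two factors of $f$ belonging to $s$ and $s'$ both vanish at $\xi$. So $f$ does not generate $I_\xi$, and $X_{w_0}$ is not Gorenstein at $x_u$.
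\end{proof}

\end{document}
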